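\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\AAA{\mathbb{A}}
\newcommand\CC{\mathbb{C}}
\newcommand\LL{\mathbb{L}}
\newcommand\PP{\mathbb{P}}
\newcommand\bC{\mathbf{C}}
\newcommand\bD{\mathbf{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cI{\mathcal{I}}
\newcommand\cK{\mathcal{K}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cY{\mathcal{Y}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\fN{\mathfrak{N}}
\newcommand\sR{\mathsf{R}}
\newcommand\sw{\mathsf{w}}
\newcommand\sz{\mathsf{z}}
\newcommand\ch{\operatorname{ch}}
\newcommand\td{\operatorname{td}}
\newcommand\Res{\operatorname{Res}}
\newcommand\RHom{R\mathcal{H}om}
\newcommand\pt{\mathrm{pt}}
\newcommand\vd{\mathrm{vd}}
\newcommand\vir{\mathrm{vir}}
\newcommand\SW{\mathrm{SW}}
\newcommand\om{\omega}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
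\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The virtual Segre--Verlinde correspondence]{Vanishing moments and the virtual Segre--Verlinde correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a smooth complex projective surface with $b_1(S)=0$, and let $M$ be a moduli space of Gieseker stable sheaves on $S$, of any positive rank, with no strictly semistable points. We prove that the virtual holomorphic Euler characteristic of every determinant line bundle on $M$ is the top virtual Chern number of an explicit tautological class. This is the numerical form of the virtual Segre--Verlinde correspondence conjectured by G\"ottsche and Kool. It shows that their Verlinde formula follows from their Segre formula, with the universal series matched as they predicted.
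\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth, connected, complex projective surface with $b_1(S)=0$, canonical class $K$ and polarization $H$. We identify classes in $K$-theory with their Chern characters in $H^*(S):=H^*(S;\CC)$, write $\pt$ for the class of a point and $F^\vee$ for the dual of $F$, and set
\[
\chi_h:=\chi(\cO_S)=1+p_g,\qquad \chi(F):=\int_SF\td(S),\qquad \chi(F,G):=\chi(F^\vee G).
\]
A \emph{type} is a triple $y=(\rho,c_1,c_2)$ of a positive rank and algebraic Chern classes; the same letter denotes its Chern character. We call $y$ \emph{regular} if every Gieseker semistable sheaf of type $y$ is stable. The moduli space $M$ of these sheaves is then projective and has a virtual class of dimension $\vd=\vd(y)=\chi_h-\chi(y,y)$.

Let $E$ be a possibly twisted universal sheaf and $\pi:S\times M\to M$ the projection. For $\alpha\in H^*(S)$, and for $v\in K^0(S)$ with $\chi(yv)=0$, put
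\begin{align*}
\ch\tau(\alpha)&:=-\pi_*\big(\ch(E\otimes(\det E)^{-1/\rho})\,\alpha\td(S)\big),\\
\lambda(v)&:=\det\big(R\pi_*(E\otimes v)\big)^{-1}.
\end{align*}
The \emph{virtual Segre numbers} are the integrals $\int_{[M]^{\vir}}c(\tau(\alpha))$ and the \emph{virtual Verlinde numbers} are the Euler characteristics $\chi^{\vir}(M,\lambda(v))$. If $v$ has rank $r$, we write
\[
s:=\rho+r,\qquad \kappa:=r/\rho,\qquad L:=c_1(v)+\kappa c_1 .
\]
The line bundle $\lambda(v)$ is denoted by $\mu(L)\otimes E^{\otimes r}$ in \cite{GK}.

The conjectural formulas for these numbers involve the following series in a variable $T$:
\begin{equation}\label{eq:series}
\begin{gathered}
u_0=1-\kappa T,\qquad u_1=1+(1-\kappa)T,\qquad u_2=1-\kappa(1-\kappa)T,\\
\sz^2=Tu_0^{-\kappa},\qquad \sw^2=Tu_0^{-\kappa^2}u_1^{\kappa^2-1},\\
\mathsf V=u_0^{-r}u_1^{s},\qquad \mathsf G=u_1/u_0,\qquad \mathsf W=(\mathsf G/\mathsf V)^{1/2},\\
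\mathsf X^2=u_0^{rs-1-\kappa}u_1^{1-s^2}u_2^{-1},\qquad \mathsf F=u_0^{1-\kappa^2}u_1^{\kappa^2}u_2^{-1}.
\end{gathered}
\end{equation}
Here $\sw=\sz+O(\sz^3)$, and the square roots $\mathsf W,\mathsf X$ have constant term one. Given series $\mathsf Y_0,\dots,\mathsf Y_{\rho-1}$ in $\sz$ with constant term one, and invertible series $\mathsf Z_0$ and $\mathsf Z_{jk}$ for $1\le j\le k\le\rho-1$, put
\begin{multline*}
\Sigma(L;\mathsf Y,\mathsf Z):=\rho^{2-\chi_h}\mathsf Y_0^{LK}\mathsf Z_0^{K^2}\\
\times\sum_{a_1,\dots,a_{\rho-1}}\ \prod_{j=1}^{\rho-1}e^{2\pi i j\,a_jc_1/\rho}\,\SW(a_j)\mathsf Y_j^{a_jL}\prod_{j\le k}\mathsf Z_{jk}^{a_ja_k}.
\end{multline*}
The $a_j$ range over $H^2(S;\mathbb Z)$, and $\SW(a)$ is the Seiberg--Witten invariant of the spin$^c$ structure with first Chern class $2a-K$.

\begin{conj}[G\"ottsche and Kool {\cite[Conjectures 1.7, 2.8, 2.9]{GK}}]\label{conj:GK}
There are series $\mathsf Y,\mathsf Z,\mathsf A,\mathsf B$, depending only on $\rho$ and $r$, such that for $p_g>0$, regular $y$, and $\alpha\in K^0(S)$ of rank $s$,
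\begin{align}
\label{eq:Segre}
\int_{[M]^{\vir}}c(\tau(\alpha))&=[\sz^{\vd}]\ \mathsf V^{c_2(\alpha)}\mathsf W^{c_1(\alpha)^2}\mathsf X^{\chi_h}\,\Sigma(c_1(\alpha);\mathsf Y,\mathsf Z),\\
\label{eq:Verlinde}
\chi^{\vir}(M,\lambda(v))&=[\sw^{\vd}]\ \mathsf G^{L(L-K)/2+\chi_h}\mathsf F^{\chi_h/2}\,\Sigma(L;\mathsf A,\mathsf B).
\end{align}
The two sets of series are related by
\begin{equation}\label{eq:SV}
\mathsf A_0=\mathsf W\mathsf Y_0,\qquad \mathsf A_j=\mathsf Y_j\quad(j\ge1),\qquad \mathsf B=\mathsf Z.
\end{equation}
\end{conj}

The relation \eqref{eq:SV} is the \emph{virtual Segre--Verlinde correspondence}. We prove it as an identity between the numbers themselves, in a form that does not presuppose any universal series.

\begin{thm}\label{thm:main}
Let $y$ be a regular type of rank $\rho$ on $S$, and let $v\in K^0(S)$ have rank $r$ and satisfy $\chi(yv)=0$. Choose $\xi\in H^{2,0}(S)\oplus H^{0,2}(S)$ with $\xi^2=-2rp_g/\rho$, and put
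\begin{equation}\label{eq:alpha}
\alpha:=(v+y^\vee)\,e^{c_1/\rho}+\xi-\frac{p_g}{\rho}\,\pt.
\end{equation}
Then
\[
\chi^{\vir}(M,\lambda(v))=\int_{[M]^{\vir}}c(\tau(\alpha)).
\]
\end{thm}

Equivalently, $\alpha$ is the class of rank $s$ with $c_1(\alpha)=L+\xi$ for which $\tau(\alpha)$ has rank $\vd-1$. The last two terms in \eqref{eq:alpha} are needed. For $y=(1,0,1)$, so that $M=S$, the theorem is the Riemann--Roch formula, and omitting them produces an error of $(1-r)p_g$.

\begin{cor}\label{cor:main}
Let $p_g>0$, let $y$ be regular, and fix $r$. If \eqref{eq:Segre} holds on $M$ for all $\alpha\in K^0(S)$ of rank $\rho+r$, with some series $\mathsf Y,\mathsf Z$, then \eqref{eq:Verlinde} holds on $M$ for all $v$ of rank $r$, with the series given by \eqref{eq:SV}.
\end{cor}

Thus Conjecture \ref{conj:GK} reduces to its first formula, in every rank. We do not prove the formula \eqref{eq:Segre} itself, and Theorem \ref{thm:main} does not depend on it.

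\subsection{Background}
For Hilbert schemes of points, Johnson \cite{Joh} predicted the correspondence on the basis of strange duality, and Marian, Oprea and Pandharipande \cite{MOP} made it explicit. G\"ottsche and Mellit \cite{GM} proved this rank one case using Macdonald polynomials. G\"ottsche and Kool \cite{GK} formulated the higher rank version and tested it to finite order in low ranks. Oberdieck \cite{Ob} proved it for K3 surfaces by reduction to rank one. Further conjectures on the universal series appear in \cite{Go}, and the Segre series are studied through supersymmetric gauge theory in \cite{FM,FS}. As far as we know, the literature contains no proof in higher rank for any class of surfaces of general type. Theorem \ref{thm:main} covers all ranks and all surfaces with $b_1=0$, including those with $p_g=0$.

One step of our proof is in the spirit of the work of Feehan and Leness \cite{FL} on Witten's conjecture. Their cobordism formula contains coefficients which they cannot compute. Using blown-up examples, they show that the unknown part is a polynomial of small degree. It then contributes nothing, because superconformal simple type makes the low moments of the Seiberg--Witten invariants vanish.

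We work with Mochizuki's cobordism of Bradlow pairs \cite{Moc}, whose wall terms we never evaluate. We compare its Seiberg--Witten factor in cohomology and in $K$-theory on one blown-up example. The relations that we need in rank $\rho$ then hold for the wall terms up to an error. We show that this error is equivalent to a polynomial of small degree in the hyperplane class (Lemma \ref{lem:poly}), and the low moments of that class vanish (Corollary \ref{cor:moments}).

Several ingredients are borrowed. Bojko, Lim and Moreira \cite{BLM} proved the Virasoro constraints of van Bree \cite{vB} for $p_g=0$, by an induction on the rank through Bradlow pairs that starts from Moreira's theorem \cite{Mor}. We exponentiate these constraints, and our induction has the same outline as theirs. The curve $x=c+z+b/z$ used below is the Seiberg--Witten curve of \cite{MN}, and \eqref{eq:Y} is the limit of the simplest $qq$-character identity of \cite{Nek}. Degenerate Seiberg--Witten curves were first combined with Mochizuki's formula in \cite{GNY}. The reduction to symmetric products of a rational curve follows \cite{OP}.

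\subsection{Outline}
Section \ref{sec:prelim} sets up descendants, expresses the Todd class through the substitution $x\mapsto e^x-1$, and treats $p_g=0$. Section \ref{sec:cob} states the cobordism formula and the inductive statement, Proposition \ref{prop:main}. Section \ref{sec:wall} proves that statement in rank one and constrains the wall terms in higher rank. Section \ref{sec:proofs} completes the induction and deduces Theorem \ref{thm:main} and Corollary \ref{cor:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Descendant invariants}
Fix a type $y$ of rank $\rho$. Let $\AAA$ be the polynomial algebra on symbols $p_k(F)$ of degree $k\ge1$, which are linear in $F\in H^*(S)$. Put $p_0(F):=\chi(yF)$, and $p(g;F):=\sum g_kp_k(F)$ for $g=\sum g_kx^k$. On a family $E$ of sheaves of type $y$, the symbol $p_k(F)$ stands for $k!$ times the component of complex degree $k$ of $\pi_*(\ch(E)F\td(S))$. Thus $p(g;F)$ is the sum of $g$ over the Chern roots of $R\pi_*(E\otimes F)$.

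Twisting $E$ by a line bundle on the base translates $x$. This action is generated by the derivation $\partial p(g;F)=p(g';F)$. Define
\[
\om:=p_1(\pt)/\rho,\qquad \bar p(g;F):=p(g(x-\om);F),\qquad \bar p_k(F):=\bar p(x^k;F).
\]
The \emph{normalized descendants} $\bar p_k(F)$ generate $\bar\AAA:=\ker\partial$, subject only to $\bar p_1(\pt)=0$. We have $\AAA=\bar\AAA[\om]$ and $\partial=\partial/\partial\om$. Writing $\bar\AAA_d$ for the part of degree $d$, we introduce the rings
\[
\widehat\AAA:=\prod_{d\ge0}\bar\AAA_d[[\om]]\ \subset\ \LL:=\prod_{d\ge0}\bar\AAA_d((\om)).
\]
For regular $y$, let $D_y:\bar\AAA\to\CC$ be integration over $[M]^{\vir}$. Any linear form $D$ on $\bar\AAA$ that vanishes outside one degree determines a linear form $\bD$ on $\LL$, by
\[
\bD(\varphi\Phi):=\Res(\varphi)\,D(\Phi),\qquad \varphi\in\CC((\om)),\quad\Phi\in\bar\AAA,
\]
where $\Res$ is the residue at $\om=0$. Note that $\bD\circ\partial=0$. For $\Phi\in\widehat\AAA$ we set $D(\Phi):=\bD(\Phi/\om)$, which amounts to putting $\om=0$.

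Choose bases $(F_i)$ and $(F^i)$ of $H^*(S)$ with $\chi(F_iF^j)=\delta_{ij}$. For two families $E_1,E_2$, put
\[
\sR_{12}\big(g(x)h(x')\big):=\sum_ip(g;F_i)(E_1)\ p\big(h;(F^i)^\vee\big)(E_2),
\]
and extend linearly to power series in $x,x'$. We write $\sR$ when $E_1=E_2$. By Grothendieck--Riemann--Roch and the K\"unneth formula,
\[
\sR_{12}(e^{x'-x})=\ch R\pi_*\RHom(E_1,E_2).
\]

\subsection{The Todd class as a Jacobian}
Let $f(x):=e^x-1$, and define a ring homomorphism by $f^*p(g;F):=p(g\circ f;F)$. Then $f^*(1+\om)$ is $e^\om$ times a series in normalized descendants with constant term one. Likewise $f^*\bar p_k(F)$ is $e^{k\om}$ times such a series with terms of degree at least $k$. Hence $f^*$ acts continuously on $\widehat\AAA$ and on $\LL$. Put
\[
J:=\exp\sR\Big(\log\frac{f(x')-f(x)}{x'-x}\Big),\qquad J_V:=\exp p\Big(\log\frac{f(x)}x;\cO\Big).
\]
The virtual tangent complex is $-R\pi_*\RHom(E,E)$ up to trivial summands, and $e^{x'}-e^x=e^{x'}(1-e^{-(x'-x)})$. Therefore
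\begin{equation}\label{eq:J}
J=\td(T^{\vir})\exp p_1(y^\vee),\qquad \partial J=\chi(y,y)J.
\end{equation}

We say that $\Phi\in\widehat\AAA$ has \emph{weight} $e$ if $\Phi=\sum_d(1+\om)^{e-d}\Phi_d$ with $\Phi_d\in\bar\AAA_d$. Weights add under multiplication, and $\partial f^*\Phi=e\,f^*\Phi$ for such $\Phi$. We call $\Phi$ \emph{balanced} if it has weight $-\chi(y,y)$. In that case $Jf^*\Phi$ is independent of $\om$.

\subsection{Virasoro constraints}
For $\theta\in\CC[[x]]$, let $R_\theta$ be the derivation $p(g;F)\mapsto p(\theta g';F)$, and let
\[
L_\theta:=R_\theta+\sR\Big(\frac{\theta(x')-\theta(x)}{x'-x}\Big).
\]
For $\theta=x^{k+1}$ this is the operator $\mathsf R_k+\mathsf T_k$ of \cite{BLM}. We use their theorem in its formulation for the normalized universal sheaf.

\begin{thm}[{\cite[Theorem A and Section 2]{BLM}}]\label{thm:BLM}
If $p_g=0$ and $y$ is regular, then for all $\theta\in\CC[x]$ and $\Phi\in\AAA$,
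\[
D_y\big(L_\theta\Phi-\rho^{-1}\partial(p(\theta;\pt)\Phi)\big)=0.
\]
\end{thm}

\begin{prop}\label{prop:pgzero}
If $p_g=0$ and $y$ is regular, then $\bD_y(Jf^*\Psi)=\bD_y(\Psi)$ for all $\Psi\in\LL$.
\end{prop}

\begin{proof}
We first show that $\bD_y\circ L_\theta=0$. By continuity it suffices to consider polynomial $\theta$ and elements $\Phi\om^{-k}$ with $\Phi\in\bar\AAA$. There is no residue if $k\le0$. The case $k=1$ is Theorem \ref{thm:BLM}, because
\[
L_\theta(\Phi/\om)=L_\theta(\Phi)/\om-p(\theta;\pt)\Phi/(\rho\om^2).
\]
Larger $k$ follow by induction, from $[\partial,L_\theta]=L_{\theta'}$ and $\bD_y\circ\partial=0$.

Now let $f_t(x):=(e^{tx}-1)/t$, so that $f_0(x)=x$. Define $f_t^*$ and $J_t$ as above, and put $\theta_t:=\partial_tf_t/f_t'$. The chain rule gives
\[
\partial_tf_t^*\Psi=R_{\theta_t}f_t^*\Psi,\qquad
\partial_t\log J_t=R_{\theta_t}\log J_t+\sR\Big(\frac{\theta_t(x')-\theta_t(x)}{x'-x}\Big).
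\]
Thus $\partial_t(J_tf_t^*\Psi)=L_{\theta_t}(J_tf_t^*\Psi)$. It follows that $\bD_y(J_tf_t^*\Psi)$, which is a polynomial in $t$, is constant.
\end{proof}

\subsection{Hilbert schemes of points}
Let $\cI$ be the universal ideal sheaf on $S\times S^{[n]}$.

\begin{thm}[{\cite[Proposition 3.1 and Theorem 4.2]{EGL}}]\label{thm:EGL}
Let $\Theta$ be a multiplicative characteristic class, and let $\Gamma_0,\Gamma_1,\ldots\in H^*(S)$ be classes with formal coefficients. There is a power series $\cF$, depending only on $\Theta$, such that
\begin{multline*}
\log\sum_nq^n\int_{S^{[n]}}\Theta(T_{S^{[n]}})\exp\sum_k\pi_*(\ch_k(\cI)\Gamma_k)\\
=\int_S\cF(q;\Gamma_0,\Gamma_1,\ldots;c_1(S),c_2(S)).
\end{multline*}
If the Euler class $e(\cO(a)^{[n]})$ of a tautological bundle is inserted on the left, the same holds with $a$ as a further argument of $\cF$.
\end{thm}

The classes $\Gamma_k$ need not be algebraic. Indeed, the recursion in \cite[Proposition 3.1]{EGL} is valid in cohomology. It writes each coefficient of the sum as a universal polynomial in integrals over $S$ of monomials in the given classes. The sum is multiplicative under disjoint unions of surfaces, so its logarithm is linear in those integrals.

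A \emph{linear insertion} is an expression
\begin{equation}\label{eq:linear}
\Phi=\exp\Big(p(W;\cO)+\sum_ip(h_i;\gamma_i)+p(g;\pt)\Big),
\end{equation}
where $\gamma_i\in H^2(S)$ and $W,h_i,g$ are polynomials in $x$ with indeterminate coefficients. The Taylor coefficients of linear insertions span $\AAA$. By Theorem \ref{thm:EGL}, the series $\cZ(\om):=\sum_nq^n\int_{S^{[n]}}\Phi(\cI e^\om)$ satisfies
\begin{equation}\label{eq:logZ}
\log\cZ=U(g)+\frac12\sum_{i,j}C(h_i,h_j)\gamma_i\gamma_j+\sum_iC_1(h_i)K\gamma_i+C_2K^2+C_3\chi_h.
\end{equation}
The coefficients are universal series in $q,\om,W$, linear in the arguments shown. In particular, inserting $p(g;\pt)$ multiplies $\cZ$ by $U(g)$.

Let $\delta$ denote the derivative with respect to $W$ in the direction $h'$. Then
\begin{equation}\label{eq:UC}
\delta U(G)=C(G',h).
\end{equation}
To see this, note that $\Gamma_0$ and $\Gamma_1$ do not occur in the second derivatives of $\cF$, since $\ch_0(\cI)=1$ and $\ch_1(\cI)=0$. Both sides of \eqref{eq:UC} are then equal to
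\[
\sum_{k,l\ge2}G^{(k)}(\om)h^{(l-1)}(\om)\frac{\partial^2\cF}{\partial\Gamma_k\partial\Gamma_l},
\]
evaluated at $c_1(S)=c_2(S)=0$ and $\Gamma_k=W^{(k-2)}(\om)$.

Finally, let $S^{[n,n+1]}$ be the nested Hilbert scheme of pairs of ideals $I'\subset I$. It has projections $\phi$ to $S^{[n]}$ and $\psi$ to $S^{[n+1]}$, and a map to $S$ given by the support of $I/I'$. Let $\ell$ be the first Chern class of the line bundle $I/I'$.

Take a locally free resolution $0\to\mathcal A\to\mathcal B\to\cI\to0$. Then $S^{[n,n+1]}$ is a zero locus of the expected dimension in two ways: in the bundle of rank one quotients of $\mathcal B$ over $S\times S^{[n]}$, and in the bundle of lines in $\mathcal A$ over $S\times S^{[n+1]}$. See \cite[Section 2]{Neg}. Put
\[
\cY(x):=x\exp\Big(-\sum_{k\ge1}\frac{p_k(\pt)}{kx^k}\Big).
\]
The projective bundle formula gives the following identities of series in $1/x$:
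\begin{equation}\label{eq:Hecke}
\phi_*\frac{\pt}{x-\ell}=\frac1{\cY(x)},\qquad \psi_*\frac{\pt}{x-\ell}=\cY(x)-x.
\end{equation}

\section{Bradlow pairs and the Segre--Verlinde correspondence}\label{sec:cob}

\subsection{The cobordism formula}
Let $y$ have rank $\rho\ge2$, and put $N:=\chi(y)$. The Euler class of $V:=R\pi_*E$ is the unit
\[
e(V):=\om^N\exp\bar p\big(\log(1+x/\om);\cO\big)\in\LL.
\]
Thus
\begin{equation}\label{eq:eV}
\frac1{e(V)}=\sum_{k\ge0}s_k\om^{-N-k},\qquad s_k\in\bar\AAA_k,\quad s_0=1,\qquad f^*e(V)=J_V\,e(V).
\end{equation}

Given an algebraic class $a$ and $n\ge0$, let $y_1$ be the type of $E_1:=\cI\otimes\cO(a)$ on $S\times S^{[n]}$. Let $E_2$ stand for the descendants of the type $y_2:=y-y_1$, and let $\om_2$ be its variable $\om$. We work with power series in the descendants of $E_1$ and the normalized descendants of $E_2$, with coefficients in $\CC((\om_2))$. The class
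\[
\fN:=R\pi_*E_2-R\pi_*\RHom(E_1,E_2)-R\pi_*\RHom(E_2,E_1)
\]
has Euler class
\[
e(\fN)=\exp\big(p(\log x;\cO)(E_2)-\sR_{12}(\log(x'-x))-\sR_{21}(\log(x'-x))\big).
\]
Each logarithm is expanded about $\pm\om_2$, so its constant term contributes an integer power of $\pm\om_2$.

\begin{thm}[Mochizuki \cite{Moc}]\label{thm:cob}
Suppose that $p_g>0$. For every type $y$ there is a linear form $D_y$ on $\bar\AAA$, vanishing outside degree $\vd(y)$, with the following properties.
\begin{enumerate}
\item If $y$ is regular, then $D_y$ is integration over $[M]^{\vir}$.
\item Tensoring with $\cO(H)$ identifies $D_y$ with $D_{ye^H}$.
\item Let $\rho\ge2$, and replace $y$ by $ye^{mH}$ with $m$ sufficiently large. Then $\bD_y(\Phi/e(V))=\bC(\Phi)$ for all $\Phi\in\AAA$, where
\begin{equation}\label{eq:C}
\bC(\Phi):=\sum_{a,n}k_{a,n}\int_{S^{[n]}}e(\cO(a)^{[n]})\ \bD_{y_2}\Big(\frac{\Phi(E_1\oplus E_2)}{e(\fN)}\Big).
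\end{equation}
The sum is finite, it involves only algebraic classes with $a^2=aK$, and the numbers $k_{a,n}$ are independent of $\Phi$.
\end{enumerate}
\end{thm}

The numbers $k_{a,n}$ are constant multiples of $\SW(a)$, but we will not need their values.

\begin{rmk}
We explain how this statement is assembled from \cite{Moc}. Let $P_\delta$ be the stack of $\delta$-stable oriented sheaves with a reduced section. Its relative hyperplane class is $\om$. The form $D_y/\rho$ is Mochizuki's integral over oriented semistable sheaves \cite[Section 7.3]{Moc}. It is defined using sheaves with a reduced section of a high twist, by inserting the Euler class of the relative tangent bundle divided by the dimension of the space of sections. This gives (1) and (2).

Next consider sheaves with two reduced sections, one of a high twist of $E$ and one of $E$, with small parameters $\delta_1,\delta_2$. For $\Phi\in\bar\AAA$ and $k\ge0$, integrate $\Phi\om^k$ times the normalized Euler class just described. When $p_g>0$, the result does not depend on $\delta_1/\delta_2$ \cite[Section 7.2]{Moc}. For $\delta_1\ll\delta_2$ it is the integral of $\Phi\om^k$ over $P_{\delta_2}$. For $\delta_2\ll\delta_1$ the stack is the projective bundle $\PP(V)$ over the stack defining $D_y$, and the integral is $\rho^{-1}\bD_y(\Phi\om^k/e(V))$.

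Finally, $P_\delta$ is empty for large $\delta$. When $p_g>0$, the transition formula for $\Phi\om^k$ has contributions only from splitting off a pair of rank one \cite[Section 7.5]{Moc}. Such pairs have virtual class $\SW(a)\,e(\cO(a)^{[n]})\cap[S^{[n]}]$, which vanishes unless $a^2=aK$ \cite[Section 6.3]{Moc}. Summing the transitions gives (3). Joyce \cite[Section 8.6]{Joy} gives another treatment of this recursion.
\end{rmk}

Since $\chi(y_1)=\chi_h-n$, counting degrees shows that each term of \eqref{eq:C} vanishes outside degree $\vd+N-1$. So does $\bD_y(\Phi/e(V))$, and hence part (3) extends to $\Phi\in\widehat\AAA$. The expansion \eqref{eq:eV} now gives our substitute for superconformal simple type.

\begin{cor}[Vanishing moments]\label{cor:moments}
For $\Phi\in\bar\AAA$, we have $\bC(\om^j\Phi)=0$ if $0\le j\le N-2$, and $\bC(\om^{N-1}\Phi)=D_y(\Phi)$.
\end{cor}

\subsection{A reformulation}
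Proposition \ref{prop:pgzero} needs a correction when $p_g>0$, and we express it by means of two extra variables. Let $c$ and $b$ have degrees one and two. For $g,h\in\CC[x]$, define $\hat g_k$ and $B(g,h)$ in $\CC[c,b]$ by
\[
g(c+z+b/z)=\hat g_0+\sum_{k\ge1}\hat g_k\big(z^k+(b/z)^k\big),\qquad B(g,h):=\sum_{k\ge1}kb^k\hat g_k\hat h_k.
\]
These expressions are homogeneous, so they extend to power series. They are unchanged when $g,h$ and $c$ are translated together.

Put $\bar c:=c-\om$ and $\bar\AAA^+:=\bar\AAA[\bar c,b]$. Define $\widehat\AAA^+$, $\LL^+$ and weights as before, with $\bar\AAA^+$ in place of $\bar\AAA$. The series
\[
\Delta:=\big((1+c)^2-4b\big)^{1/2}\in\widehat\AAA^+
\]
has weight one.

Let $\cN:=H^{2,0}(S)\oplus H^{0,2}(S)\oplus\CC\,\pt$. For $\eta\in\cN$ we have $\eta e^a=\eta$ for every algebraic divisor class $a$, and $\chi(y\eta)=\rho\chi(\eta)$. Define a derivation $\nabla_{g,\eta}$ by
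\[
\nabla_{g,\eta}\,p(h;F):=\chi(\eta,F)B(g,h),\qquad \nabla_{g,\eta}\,c=\nabla_{g,\eta}\,b=0.
\]
It kills $\om$, because $\chi(\eta,\pt)=0$, and it acts on $\LL^+$.

\begin{defn}
An extension $D$ of $D_y$ to $\bar\AAA^+$, vanishing outside degree $\vd$, is \emph{admissible} if the following hold for all $g\in\CC[x]$ and $\eta\in\cN$:
\begin{align}
\label{eq:W}
\bD\big(p(g;\eta)\Psi\big)&=\bD\big(\rho\chi(\eta)\hat g_0\Psi+\nabla_{g,\eta}\Psi\big),&&\Psi\in\LL^+,\\
\label{eq:K}
\bD(Jf^*\Psi)&=\bD(\Delta^{p_g}\Psi),&&\Psi\in\LL.
\end{align}
\end{defn}

By translation invariance, \eqref{eq:W} is equivalent to the same identity for $D$ on $\bar\AAA^+$, with $\bar p$ and $\bar c$ in place of $p$ and $c$. Admissibility is preserved by tensoring with a line bundle $\cO(a)$ on $S$. Indeed, the substitution $F\mapsto Fe^a$ fixes $J$ and $p(g;\eta)$, and it commutes with $f^*$ and $\nabla_{g,\eta}$.

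\begin{prop}\label{prop:main}
If $p_g>0$, then $D_y$ has an admissible extension for every type $y$.
\end{prop}

The next lemma lets us test \eqref{eq:K} on balanced classes.

\begin{lem}\label{lem:balanced}
Let $D$ be a linear form on $\bar\AAA^+$ that vanishes outside degree $\vd$. If $\Phi\in\widehat\AAA$ is balanced and $\varphi\in\CC((\om))$, then
\begin{align*}
\bD(Jf^*(\varphi\Phi))&=\Res\Big(\frac{\varphi}{1+\om}\Big)D(Jf^*\Phi),\\
\bD(\Delta^{p_g}\varphi\Phi)&=\Res\Big(\frac{\varphi}{1+\om}\Big)D(\Delta^{p_g}\Phi).
\end{align*}
Consequently, \eqref{eq:K} holds if and only if $D(Jf^*\Phi)=D(\Delta^{p_g}\Phi)$ for all balanced $\Phi\in\widehat\AAA$.
\end{lem}

\begin{proof}
The class $Jf^*\Phi$ is independent of $\om$. Also $f^*\varphi=\varphi(e^{\om+\epsilon}-1)$, where $\epsilon$ is a series in normalized descendants without constant term. Changing variables in the residue gives the first formula. The class $\Delta^{p_g}\Phi$ has weight $p_g-\chi(y,y)=\vd-1$, so its term of normalized degree $\vd$ carries the factor $(1+\om)^{-1}$. This gives the second formula. Every element of $\LL$ is a convergent sum of products $\varphi\Phi$, which proves the last assertion.
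\end{proof}

\section{Constraining the wall terms}\label{sec:wall}

\subsection{Algebraic preliminaries}

\begin{lem}\label{lem:derivatives}
If $G'=g$ and $H'=h$, then $\partial_c\hat G_k=\hat g_k$, $\partial_b\hat G_k=\hat g_{k+1}$, and
\begin{align*}
\partial_cB(G,H)&=B(g,H)+B(G,h)=b(\hat g_1\hat h_0+\hat g_0\hat h_1),\\
\partial_bB(G,H)&=\hat g_0\hat h_0+b\hat g_1\hat h_1.
\end{align*}
\end{lem}

\begin{proof}
Apply $\partial_c$, $\partial_b$ and $z\partial_z$ to $G(c+z+b/z)$, and take the coefficient of $z^k$. This gives the first two formulas, together with $k\hat G_k=\hat g_{k-1}-b\hat g_{k+1}$ for $k\ge1$. Substituting these, we obtain the telescoping sums
\begin{align*}
\partial_cB(G,H)&=\sum_{k\ge1}b^k\big(\hat g_k\hat h_{k-1}+\hat g_{k-1}\hat h_k-b\hat g_{k+1}\hat h_k-b\hat g_k\hat h_{k+1}\big),\\
\partial_bB(G,H)&=\sum_{k\ge1}b^{k-1}\big(\hat g_{k-1}\hat h_{k-1}-b^2\hat g_{k+1}\hat h_{k+1}\big).\qedhere
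\end{align*}
\end{proof}

Let $l(x):=\log(1+x)$, and let $u\in\CC[[c,b]]$ be the solution of $u+b/u=1+c$ with constant term one. The factorization
\[
1+c+z+b/z=u\,(1+z/u)\,(1+b/(uz))
\]
gives
\begin{equation}\label{eq:logs}
\begin{gathered}
\hat l_0=\log u,\qquad B(x,l)=b/u,\qquad B(l,l)=-\log(1-b/u^2),\\
\Delta=u-b/u=\exp\big(\hat l_0-B(l,l)\big),\qquad \partial_c\hat l_0=1/\Delta.
\end{gathered}
\end{equation}

\subsection{The invariants of rank one}
Given $W$ as in \eqref{eq:linear}, the equations
\begin{equation}\label{eq:cb}
c+B(x,W)=\om,\qquad b=-q\exp(-\hat W_0)
\end{equation}
determine $c$ and $b$ as power series in $q$, $\om$ and the coefficients of $W$. Here $B(x,W)=b\hat W_1$.

\begin{lem}\label{lem:UC}
With $c,b$ given by \eqref{eq:cb}, the coefficients in \eqref{eq:logZ} satisfy
\[
U(g)=\hat g_0+B(g,W),\qquad C(g,h)=-B(g,h),\qquad \partial_\om U(g)=\partial_c\hat g_0.
\]
\end{lem}

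\begin{proof}
For the first formula we may translate $x$ and assume that $\om=0$. Inserting $\cY(x)$ multiplies $\cZ$ by
\[
Y(x):=x\exp\Big(-\sum_{k\ge1}\frac{U(x^k)}{kx^k}\Big),
\]
where $U(x^k)$ is the value of $U$ on the $k$-th power function. Inserting $1/\cY(x)$ multiplies it by $1/Y(x)$.

On $S^{[n,n+1]}$, after multiplication by $\pt$, a linear insertion satisfies $\Phi(I')=\Phi(I)e^{-W(\ell)}$. Hence \eqref{eq:Hecke} gives
\begin{equation}\label{eq:Y}
Y=x+q\,[e^{-W}/Y]_-,
\end{equation}
where $[\ \cdot\ ]_-$ retains the negative powers of $x$. This equation determines $Y$ recursively in $q$.

Solve $x=c+z+b/z$ for $z=x+O(1)$, and put
\[
Y^*:=z\exp\Big(-\sum_{k\ge1}\hat W_k(b/z)^k\Big),\qquad Y^\dagger:=\frac bz\exp\Big(-\sum_{k\ge1}\hat W_kz^k\Big).
\]
By \eqref{eq:cb}, we have $Y^*=x+O(1/x)$ and $Y^*Y^\dagger=-qe^{-W}$. The sum $Y^*+Y^\dagger$ is invariant under $z\mapsto b/z$, so at each order in the parameters it is a polynomial in $x$. Thus $Y^*$ solves \eqref{eq:Y}, and $Y=Y^*$. Now $U(g)$ is the coefficient of $x^{-1}$ in $g\,\partial_x\log Y$. This is also the coefficient of $z^0$ in $g\,z\partial_z\log Y^*$, which is $\hat g_0+B(g,W)$.

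Next vary $\om$ and $W$, and write $w_k$ for the coefficient $\widehat{(W')}_k$. If $G'=g$, then Lemma \ref{lem:derivatives} gives
\begin{multline*}
\delta U(G)=B(G,\delta W)+\hat g_0\big[(1+bw_1)\delta c+w_0\,\delta b\big]\\
+\hat g_1\big[bw_0\,\delta c+(1+bw_1)\delta b\big].
\end{multline*}
Varying \eqref{eq:cb} shows that the two brackets equal $\delta\om-b\widehat{(\delta W)}_1$ and $-b\widehat{(\delta W)}_0$. The choice $\delta W=0$ gives $\partial_\om U(G)=\hat g_0=\partial_c\hat G_0$. The choice $\delta\om=0$ and $\delta W=h'$ gives
\[
\delta U(G)=B(G,h')-\partial_cB(G,h)=-B(g,h).
\]
By \eqref{eq:UC}, this is the formula for $C$.
\end{proof}

\begin{prop}\label{prop:rankone}
Proposition \ref{prop:main} holds in rank one.
\end{prop}

\begin{proof}
After twisting, we may assume that $y=(1,0,n)$. We treat all $n$ together. For $\varphi\in\CC[\bar c,b]$ and a linear insertion $\Phi$, define
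\[
\sum_nq^nD_{(1,0,n)}(\varphi\Phi):=\varphi(c,b)\,\cZ\quad\text{at }\om=0,
\]
with $c,b$ given by \eqref{eq:cb}. Here we let the $\gamma_i$ be a basis and let $W,h_i,g$ vanish at $0$. Taking Taylor coefficients defines extensions to $\bar\AAA^+$. They vanish outside degree $2n$, because \eqref{eq:cb} is homogeneous when $q$ has degree two.

A constant term in $W$ only rescales $q$ and multiplies $\cZ$ by a constant, consistently with \eqref{eq:cb}. Therefore, for all $\om$, inserting a series in $c$ and $b$ multiplies $\cZ(\om)$ by the value of that series on the solution of \eqref{eq:cb}.

By \eqref{eq:logZ} and Lemma \ref{lem:UC}, inserting $p(g;\pt)$ multiplies $\cZ$ by $\hat g_0+B(g,W)$. If $\eta\in H^{2,0}\oplus H^{0,2}$, then $K\eta=0$, and inserting $p(g;\eta)$ multiplies $\cZ$ by $-\sum_i(\eta\gamma_i)B(g,h_i)$. These two statements prove \eqref{eq:W}.

For \eqref{eq:K}, consider
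\[
\cZ^f(\om):=\sum_nq^n\int_{S^{[n]}}(Jf^*\Phi)(\cI e^\om).
\]
By \eqref{eq:J}, we have $J=\td(T_{S^{[n]}})\exp(p_1(\cO)-n\om)$. So Theorem \ref{thm:EGL} applies, and $\log\cZ^f$ has the form \eqref{eq:logZ} with other universal coefficients. In particular, inserting $f^*\om=p(f;\pt)$ multiplies $\cZ^f$ by a universal series $\Lambda=f(\om)+O(q)$ depending only on $q,\om,W$. For $\varphi\in\CC((\om))$, it follows that
\begin{equation}\label{eq:resLambda}
\sum_nq^n\bD_{(1,0,n)}\big(Jf^*(\varphi\Phi)\big)=\Res\big(\varphi(\Lambda)\cZ^f(\om)\big).
\end{equation}

On a rational surface, Proposition \ref{prop:pgzero} says that \eqref{eq:resLambda} equals $\Res(\varphi\cZ)$ for every $\varphi$. Changing variables in the residue, we obtain $\cZ^f(\om)=\cZ(\Lambda)\,\partial_\om\Lambda$ on such surfaces. There $\chi_h=1$, while $K^2$, the classes $\gamma_i$ and the polynomial $g$ can be varied. Thus all universal coefficients of $\log\cZ^f(\om)-\log\cZ(\Lambda)$ vanish except that of $\chi_h$, which is $\log\partial_\om\Lambda$. Hence, on every surface,
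\begin{equation}\label{eq:anomaly}
\cZ^f(\om)=\cZ(\Lambda)\,(\partial_\om\Lambda)^{\chi_h}.
\end{equation}

Compare the terms involving $g$ in \eqref{eq:anomaly}, and take $g=l$. Since $f^*p(l;\pt)=p_1(\pt)=\om$, we find that $\om$ is the value of $U(l)$ at $\Lambda$. By Lemma \ref{lem:UC} and \eqref{eq:logs}, it follows that $\partial_\om\Lambda$ is the value of $\Delta$ at $\Lambda$. Substitute \eqref{eq:anomaly} in \eqref{eq:resLambda} and use $\Lambda$ as the variable. The result is $\Res(\varphi\Delta^{p_g}\cZ)$, which proves \eqref{eq:K}.
\end{proof}

\subsection{The blown-up example and the Seiberg--Witten factor}

\begin{lem}\label{lem:SW}
Let $a$ be an algebraic class with $a^2=aK$, and write
\[
\langle\Phi\rangle_n:=\int_{S^{[n]}}e(\cO(a)^{[n]})\,\Phi(\cI\otimes\cO(a)).
\]
For all $\Phi\in\widehat\AAA$, $g\in\CC[[x]]$ and $\eta\in\cN$,
\begin{align}
\label{eq:SW1}
\langle p(g;\eta)\Phi\rangle_n&=\chi(\eta)g(0)\langle\Phi\rangle_n,\\
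\label{eq:SW2}
\langle JJ_V^{-1}f^*\Phi\rangle_n&=\langle\Phi\rangle_n.
\end{align}
\end{lem}

\begin{proof}
It suffices to consider linear insertions \eqref{eq:linear} in which $W,h_i,g$ vanish at $0$. Form the generating series in $q$ of the two sides of \eqref{eq:SW2}. By \eqref{eq:J} and Theorem \ref{thm:EGL}, their logarithms have the form \eqref{eq:logZ}, with additional universal multiples of $a^2$, $aK$ and $a\gamma_i$.

If $a=0$, both series equal $1$, because $\cO^{[n]}$ has a nowhere vanishing section for $n\ge1$. So only the additional terms occur. These do not involve the term $p(g;\pt)$, and they do not see a class $\gamma_i\in H^{2,0}\oplus H^{0,2}$. This proves \eqref{eq:SW1}.

Since $a^2=aK$, each logarithm is a universal combination of $aK$ and the $a\gamma_i$. It is therefore enough to prove \eqref{eq:SW2} when $S$ is the blow-up of $\PP^2$ at a point and $a$ is the class of the exceptional curve $\Sigma$. There $aK=-1$ and the $a\gamma_i$ are arbitrary.

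In this example, the canonical section of $\cO(\Sigma)^{[n]}$ cuts out $\Sigma^{[n]}=\PP^n$ transversally. On $S\times\PP^n$, the class of $\cI\otimes\cO(\Sigma)$ is $\cO+Fe^x$, where $-x$ is the hyperplane class and $F=\cO_\Sigma(-1-n)$. Thus $\Phi$ restricts to a series $\varphi(x)$, and $f^*\Phi$ restricts to $\varphi(f(x))$. From $\chi(F,\cO)=-n-1$ and $\chi(F,F)=1$ we obtain
\[
JJ_V^{-1}=(f(x)/x)^{-n-1}f'(x).
\]
The two sides of \eqref{eq:SW2} are therefore $(-1)^n$ times
\[
\Res_{x=0}\frac{\varphi(f(x))f'(x)}{f(x)^{n+1}}\qquad\text{and}\qquad\Res_{x=0}\frac{\varphi(x)}{x^{n+1}},
\]
which are equal.
\end{proof}

\subsection{Polynomial dependence}\label{subsec:poly}
Let $p_g>0$ and $\rho\ge2$, and assume Proposition \ref{prop:main} in rank $\rho-1$. Let $y$ be a type of rank $\rho$ with $\vd\ge0$. Twist it so that Theorem \ref{thm:cob}(3) applies and $N\ge\vd+2$.

Choose an admissible extension of each $D_{y_2}$ in \eqref{eq:C}. We extend $\bC$ to the polynomial ring
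\[
\AAA[c,b,\zeta]=\bar\AAA[\bar c,b,\zeta][\om],\qquad\deg\zeta=1,
\]
as follows. In each term of \eqref{eq:C}, we interpret $c$ and $b$ as the variables of $E_2$. We interpret $\zeta$ as the root $-c+b/c+\cdots$ of
\begin{equation}\label{eq:zeta}
\zeta^2+c\zeta+b=0,
\end{equation}
expanded in powers of $1/\om_2$. The extended form still vanishes outside degree $\vd+N-1$. We set $\nabla_{g,\eta}\zeta=0$.

\begin{lem}\label{lem:wall}
For $\Phi\in\AAA[c,b,\zeta]$, $g\in\CC[x]$ and $\eta\in\cN$,
\begin{equation}\label{eq:wall}
\bC\big(p(g;\eta)\Phi\big)=\bC\Big(\chi(\eta)\Big(\rho\hat g_0+\sum_{k\ge1}\hat g_k\zeta^k\Big)\Phi+\nabla_{g,\eta}\Phi\Big).
\end{equation}
The same identity holds with $\bar p$ and $\bar c$ in place of $p$ and $c$.
\end{lem}

\begin{proof}
In each term of \eqref{eq:C}, write $p(g;\eta)=p(g;\eta)(E_1)+p(g;\eta)(E_2)$. By \eqref{eq:SW1}, the first summand may be replaced by $\chi(\eta)g(0)$. By \eqref{eq:W} for $y_2$, the second may be replaced by $(\rho-1)\chi(\eta)\hat g_0+\nabla$, where $\nabla$ is the derivation $\nabla_{g,\eta}$ in the variables of $E_2$. It acts on $\Phi(E_1\oplus E_2)$ to give $(\nabla_{g,\eta}\Phi)(E_1\oplus E_2)$, and it also acts on $1/e(\fN)$.

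Serre duality and the equality $\eta e^K=\eta$ give
\[
\sum_i\chi\big(\eta,(F^i)^\vee\big)F_i=\eta=\sum_i\chi(\eta,F_i)(F^i)^\vee.
\]
Put $\beta(x):=B(g,\log(\,\cdot\,-x))$, a power series in $x$. Then
\[
\nabla\log\frac1{e(\fN)}=2\,p(\beta;\eta)(E_1)-\chi(\eta)\beta(0).
\]
By \eqref{eq:SW1}, this may be replaced by $\chi(\eta)\beta(0)$.

Equation \eqref{eq:zeta} gives $c+z+b/z=-\zeta\,(1-z/\zeta)(1-b/(\zeta z))$. Hence
\[
\beta(0)=-\sum_{k\ge1}\hat g_k(b/\zeta)^k,\qquad g(0)=\hat g_0+\sum_{k\ge1}\hat g_k\big(\zeta^k+(b/\zeta)^k\big).
\]
Adding the contributions gives \eqref{eq:wall}. The normalized version follows on replacing $g(x)$ by $g(x-\om)$, since $\nabla_{g,\eta}\om=0$.
\end{proof}

The identity \eqref{eq:wall} differs from \eqref{eq:W} only by multiples of $\zeta$. We now show that these are invisible. Let $\cK\subset\AAA[c,b,\zeta]$ be the linear span of the multiples of $\zeta^2+c\zeta+b$ and of the differences between the two arguments of $\bC$ in Lemma \ref{lem:wall}. Thus $\bC(\cK)=0$.

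\begin{lem}\label{lem:poly}
Let $\Pi$ be a product of $\nu$ normalized descendants, let $\varphi\in\CC[\bar c,b,\zeta]$, and let $j\ge\nu+1$. Then $\om^j\varphi\Pi$ is congruent modulo $\cK$ to a polynomial in $\om$ of degree at most $j$ with coefficients in $\bar\AAA$.
\end{lem}

\begin{proof}
We use induction on $\nu$. Consider terms $\om^i\varphi'\Pi'$, where $i\in\{j-1,j\}$, $\varphi'\in\CC[\bar c,b,\zeta]$, and $\Pi'$ is a product of fewer than $\nu$ normalized descendants. There are none if $\nu=0$, and otherwise they satisfy the conclusion by induction. We write $\equiv$ for congruence modulo $\cK$ and the span of these terms. Below, $i\in\{j-1,j\}$ and $\psi\in\CC[\bar c,b,\zeta]$. Each derivation in the normalized form of \eqref{eq:wall} removes a factor when it acts on $\Pi$.

Take $g=x$ and $\eta=\pt$. Since $\bar p_1(\pt)=0$, we obtain
\[
\om^i(\rho\bar c+\zeta)\psi\Pi\equiv0.
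\]
So we may replace $\bar c$ by $-\zeta/\rho$ wherever it occurs. Next, \eqref{eq:zeta} reads $\om\zeta=-(\zeta^2+\bar c\zeta+b)$, and therefore
\[
\om^j\zeta\psi\Pi\equiv-\om^{j-1}\big((1-1/\rho)\zeta^2+b\big)\psi\Pi.
\]
Applying this to the part of $\varphi$ that is odd in $\zeta$, we reduce to terms $\om^i\psi\Pi$ with $\psi\in\CC[b,\zeta^2]$.

Since $p_g>0$, we can choose $\sigma\in H^{2,0}$ and $\sigma'\in H^{0,2}$ with $\sigma\sigma'=1$. Consider the element
\[
\om^i\,\bar p_2(\pt)^m\,\bar p_1(\sigma)^k\,\bar p_1(\sigma')^k\,\Pi\ \in\ \om^i\bar\AAA.
\]
Use Lemma \ref{lem:wall} to eliminate the $m+2k$ new factors one at a time. Any resulting term in which a derivation has acted on $\Pi$ is $\equiv0$. Among the new factors, the only nonzero contraction is between $\bar p_1(\sigma)$ and $\bar p_1(\sigma')$, and it equals $\chi(\sigma,\sigma')B(x,x)=-b$. Each factor $\bar p_2(\pt)$ becomes $\rho(\bar c^2+2b)+2\bar c\zeta+\zeta^2$. After replacing $\bar c$ by $-\zeta/\rho$, we find that our element is congruent to
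\[
\om^i\,k!\,(-b)^k\big((1-1/\rho)\zeta^2+2\rho b\big)^m\,\Pi.
\]
Because $\rho\ge2$, the polynomials that occur here span $\CC[b,\zeta^2]$. This completes the induction.
\end{proof}

\begin{cor}\label{cor:zeta}
For every $\Phi\in\bar\AAA[\bar c,b,\zeta]$, we have $\bC(\om^{N-1}\zeta\Phi)=0$.
\end{cor}

\begin{proof}
By homogeneity we may assume that $\Phi$ has degree $\vd-1$. Its monomials then contain at most $\vd-1\le N-3$ descendants. By \eqref{eq:zeta},
\[
\bC(\om^{N-1}\zeta\Phi)=-\bC\big(\om^{N-2}(\zeta^2+\bar c\zeta+b)\Phi\big).
\]
Lemma \ref{lem:poly} replaces the argument on the right by a polynomial in $\om$ of degree at most $N-2$ with coefficients in $\bar\AAA$. By Corollary \ref{cor:moments}, the form $\bC$ vanishes on it.
\end{proof}

\section{Proofs of main results}\label{sec:proofs}

\begin{proof}[Proof of Proposition \ref{prop:main}]
We use induction on $\rho$, starting from Proposition \ref{prop:rankone}. If $\vd<0$, the zero extension is admissible. Otherwise we twist $y$ and extend $\bC$ as in Section \ref{subsec:poly}, and define
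\[
D_y(\Phi):=\bC(\om^{N-1}\Phi),\qquad\Phi\in\bar\AAA^+.
\]
This form vanishes outside degree $\vd$, and it extends the original $D_y$ by Corollary \ref{cor:moments}. Lemma \ref{lem:wall} and Corollary \ref{cor:zeta} show that it satisfies \eqref{eq:W}.

To prove \eqref{eq:K}, let $\Phi\in\widehat\AAA$ be balanced. By \eqref{eq:eV},
\[
\frac{\om^{N-1}\Phi}{e(V)}=\sum_{k\ge0}\frac{(1+\om)^k}{\om^{k+1}}\cdot\frac{s_k\Phi}{(1+\om)^k}.
\]
The second factor in each summand is balanced, and the residue of $(1+\om)^{k-1}\om^{-k-1}$ is $\delta_{k0}$. So Lemma \ref{lem:balanced}, equation \eqref{eq:eV} and Theorem \ref{thm:cob} give
\begin{equation}\label{eq:step1}
D_y(Jf^*\Phi)=\bD_y\Big(Jf^*\frac{\om^{N-1}\Phi}{e(V)}\Big)=\bC\big(JJ_V^{-1}f^*(\om^{N-1}\Phi)\big).
\end{equation}

It follows from the definitions that
\[
(JJ_V^{-1})(E_1\oplus E_2)=(JJ_V^{-1})(E_1)\cdot J(E_2)\cdot\frac{e(\fN)}{f^*e(\fN)}.
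\]
In each term of \eqref{eq:C}, the integrand for the right side of \eqref{eq:step1} is therefore
\[
(JJ_V^{-1})(E_1)\cdot J(E_2)\cdot f^*\Big(\frac{(\om^{N-1}\Phi)(E_1\oplus E_2)}{e(\fN)}\Big).
\]
Apply \eqref{eq:SW2} in the variables of $E_1$, and apply \eqref{eq:K} for $y_2$ in the variables of $E_2$. This yields
\[
D_y(Jf^*\Phi)=\bC(\om^{N-1}\Delta^{p_g}\Phi).
\]

Since $\Delta^{p_g}\Phi$ has weight $\vd-1$, it equals $\sum_d(1+\om)^{\vd-1-d}\Phi_d$ with $\Phi_d\in\bar\AAA^+_d$. Only its part of total degree $\vd$ contributes, and that part is
\[
\sum_{d\le\vd}\binom{\vd-1-d}{\vd-d}\om^{\vd-d}\Phi_d=\Phi_{\vd}.
\]
Hence $D_y(Jf^*\Phi)=D_y(\Phi_{\vd})=D_y(\Delta^{p_g}\Phi)$. Lemma \ref{lem:balanced} now gives \eqref{eq:K}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\beta:=v+y^\vee$ and $\Phi_0:=\exp(-p(l;\beta))$, where $l=\log(1+x)$ as before. The class $\Phi_0$ has weight $-\chi(y\beta)=-\chi(y,y)$, so it is balanced. By \eqref{eq:J},
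\[
Jf^*\Phi_0=\td(T^{\vir})\exp(-p_1(v))=\td(T^{\vir})\ch\lambda(v).
\]
The virtual Riemann--Roch theorem \cite{FG} identifies $\chi^{\vir}(M,\lambda(v))$ with $D_y(Jf^*\Phi_0)$. We apply Lemma \ref{lem:balanced}, using Proposition \ref{prop:pgzero} if $p_g=0$ and Proposition \ref{prop:main} if $p_g>0$. In both cases
\begin{equation}\label{eq:almost}
\chi^{\vir}(M,\lambda(v))=D_y(\Delta^{p_g}\Phi_0).
\end{equation}

Put $\eta:=\xi-(p_g/\rho)\pt\in\cN$ and $\Phi_t:=\exp(-p(l;\beta+t\eta))$. Since $\alpha e^{-c_1/\rho}=\beta+\eta$, the class $c(\tau(\alpha))$ is the value of $\Phi_1$ at $\om=0$. If $p_g=0$, then $\eta=0$ and the proof is complete.

Suppose that $p_g>0$. We have
\[
\rho\chi(\eta)=-p_g,\qquad\chi(\eta,\beta)=-sp_g/\rho,\qquad\chi(\eta,\eta)=-\xi^2=2rp_g/\rho.
\]
For any series $m$ in $\bar c$ and $b$, equation \eqref{eq:W} therefore gives
\[
\frac d{dt}D_y(m\Phi_t)=p_g\,D_y\Big(m\Big(\hat l_0+\frac{2rt-s}\rho B(l,l)\Big)\Phi_t\Big).
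\]
It follows that $D_y(m_t\Phi_t)$ is independent of $t$, where
\[
m_t:=\exp\Big(p_g(1-t)\hat l_0+p_g\,\frac{r(1-t^2)-s(1-t)}\rho\,B(l,l)\Big).
\]
Now $m_1=1$. Also $m_0=\Delta^{p_g}$, by \eqref{eq:logs} and because $r-s=-\rho$. Thus $D_y(\Delta^{p_g}\Phi_0)=D_y(\Phi_1)$, and the theorem follows from \eqref{eq:almost}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
We keep the notation of the preceding proof and set $\om=0$, so that $c=\bar c$. Consider the linear form $m\mapsto D_y(m\Phi_0)$ on $\CC[[c,b]]$. By \eqref{eq:W} with $g=x$ and $\eta=\pt$, it vanishes on the ideal generated by $\rho c-sB(x,l)$.

Put $T:=-B(x,l)=-b/u$. The quotient by this ideal is $\CC[[T]]$, and in it $c=-(1+\kappa)T$. From $u=1+c+T$ and \eqref{eq:logs}, we obtain
\[
u=u_0,\qquad\Delta=u_1,\qquad\exp(-B(l,l))=u_1/u_0.
\]
The class $\alpha_0:=\beta e^{c_1/\rho}$ has rank $s$ and first Chern class $L$. For an integer $k$, repeated use of \eqref{eq:W} with $g=l$ and $\eta=\pt$ gives
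\[
\int_{[M]^{\vir}}c(\tau(\alpha_0-k\,\pt))=D_y\big(e^{k(\rho\hat l_0-sB(l,l))}\Phi_0\big)=D_y(\mathsf V^k\Phi_0).
\]

Both sides of \eqref{eq:Segre} are polynomials in $c_1(\alpha)$ and $c_2(\alpha)$. So the formula extends to the rational algebraic classes $\alpha_0-k\,\pt$, whose second Chern class is $c_2(\alpha_0)+k$. Therefore
\begin{equation}\label{eq:mT}
D_y(m\Phi_0)=[\sz^{\vd}]\ m\,\mathsf V^{c_2(\alpha_0)}\mathsf W^{L^2}\mathsf X^{\chi_h}\,\Sigma(L;\mathsf Y,\mathsf Z)
\end{equation}
for $m=\mathsf V^k$. Both sides vanish on high powers of $T$, and $\mathsf V=1+\rho T+\cdots$. Hence \eqref{eq:mT} holds for all $m\in\CC[[T]]$. By \eqref{eq:almost}, the choice $m=u_1^{\chi_h-1}$ computes $\chi^{\vir}(M,\lambda(v))$.

It remains to change variables. Write $c_2(\alpha_0)=L(L-K)/2+e$. Expanding the equality $\chi(\alpha_0\,ye^{-c_1/\rho})=\chi_h-\vd$ gives
\[
2\rho e=(1-\kappa)(\vd-\chi_h)+\rho s\chi_h.
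\]
The definitions \eqref{eq:series} give
\[
(\sz/\sw)^2=\mathsf V^{(1-\kappa)/\rho},\qquad \frac{d\sz}{\sz}=u_1\frac{d\sw}{\sw},\qquad (\sw/\sz)^2\,\mathsf V^s\mathsf X^2u_0^2=\mathsf F.
\]
Together with $\mathsf V\mathsf W^2=\mathsf G$, the first of these yields
\[
\sz^{-\vd}\,\mathsf V^{c_2(\alpha_0)}\mathsf W^{L^2}=\sw^{-\vd}\big((\sw/\sz)\mathsf V^{s/2}\big)^{\chi_h}\mathsf G^{L(L-K)/2}\mathsf W^{LK}.
\]
Write the coefficient in \eqref{eq:mT} as a residue, and use the other two relations and $u_1=u_0\mathsf G$. We conclude that
\[
\chi^{\vir}(M,\lambda(v))=[\sw^{\vd}]\ \mathsf G^{L(L-K)/2+\chi_h}\mathsf F^{\chi_h/2}\,\mathsf W^{LK}\,\Sigma(L;\mathsf Y,\mathsf Z).
\]
This is \eqref{eq:Verlinde} with the series \eqref{eq:SV}.
\end{proof}

\begin{rmk}
The proof uses neither the numbers $k_{a,n}$ in \eqref{eq:C} nor the values of $C_1,C_2,C_3$ in \eqref{eq:logZ}. For this reason it applies uniformly to all ranks and all surfaces. For the same reason it gives no formula for the series $\mathsf Y$ and $\mathsf Z$.
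\end{rmk}

\begin{thebibliography}{99}

\bibitem{BLM} A. Bojko, W. Lim and M. Moreira, \emph{Virasoro constraints for moduli of sheaves and vertex algebras}, Invent. Math. \textbf{236} (2024), 387--476; arXiv:2210.05266.

\bibitem{vB} D. van Bree, \emph{Virasoro constraints for moduli spaces of sheaves on surfaces}, arXiv:2109.04889.

\bibitem{EGL} G. Ellingsrud, L. G\"ottsche and M. Lehn, \emph{On the cobordism class of the Hilbert scheme of a surface}, J. Algebraic Geom. \textbf{10} (2001), 81--100.

\bibitem{FG} B. Fantechi and L. G\"ottsche, \emph{Riemann--Roch theorems and elliptic genus for virtually smooth schemes}, Geom. Topol. \textbf{14} (2010), 83--115.

\bibitem{FL} P. M. N. Feehan and T. G. Leness, \emph{Superconformal simple type and Witten's conjecture}, Adv. Math. \textbf{356} (2019), 106821.

\bibitem{FM} E. Furrer and J. Manschot, \emph{Universal functions for topological correlators}, arXiv:2602.20279.

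\bibitem{FS} E. Furrer and R. K. Singh, \emph{$\mathrm{SU}(N)$ QCD, four-manifolds and Segre numbers}, arXiv:2610.03874.

\bibitem{Go} L. G\"ottsche, \emph{Blowup formulas for Segre and Verlinde numbers of surfaces and higher rank Donaldson invariants}, arXiv:2109.13144.

\bibitem{GK} L. G\"ottsche and M. Kool, \emph{Virtual Segre and Verlinde numbers of projective surfaces}, J. London Math. Soc. \textbf{106} (2022), 2562--2608.

\bibitem{GM} L. G\"ottsche and A. Mellit, \emph{Refined Verlinde and Segre formula for Hilbert schemes}, arXiv:2210.01059.

\bibitem{GNY} L. G\"ottsche, H. Nakajima and K. Yoshioka, \emph{Donaldson $=$ Seiberg--Witten from Mochizuki's formula and instanton counting}, Publ. Res. Inst. Math. Sci. \textbf{47} (2011), 307--359.

\bibitem{Joh} D. Johnson, \emph{Universal series for Hilbert schemes and strange duality}, Int. Math. Res. Not. (2020), 3130--3152.

\bibitem{Joy} D. Joyce, \emph{Enumerative invariants and wall-crossing formulae in abelian categories}, arXiv:2111.04694.

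\bibitem{MOP} A. Marian, D. Oprea and R. Pandharipande, \emph{The combinatorics of Lehn's conjecture}, J. Math. Soc. Japan \textbf{71} (2019), 299--308.

\bibitem{MN} A. Marshakov and N. Nekrasov, \emph{Extended Seiberg--Witten theory and integrable hierarchy}, J. High Energy Phys. (2007), no.~1, 104.

\bibitem{Moc} T. Mochizuki, \emph{Donaldson type invariants for algebraic surfaces: transition of moduli stacks}, Lecture Notes in Math. \textbf{1972}, Springer, 2009; see also arXiv:math/0210211.

\bibitem{Mor} M. Moreira, \emph{Virasoro conjecture for the stable pairs descendent theory of simply connected $3$-folds (with applications to the Hilbert scheme of points of a surface)}, J. London Math. Soc. \textbf{106} (2022), 154--191.

\bibitem{Neg} A. Negu\c{t}, \emph{Shuffle algebras associated to surfaces}, Selecta Math. \textbf{25} (2019), Paper No.~36.

\bibitem{Nek} N. Nekrasov, \emph{BPS/CFT correspondence: non-perturbative Dyson--Schwinger equations and $qq$-characters}, J. High Energy Phys. (2016), no.~3, 181.

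\bibitem{Ob} G. Oberdieck, \emph{Universality of descendent integrals over moduli spaces of stable sheaves on K3 surfaces}, SIGMA \textbf{18} (2022), 076.

\bibitem{OP} D. Oprea and R. Pandharipande, \emph{Quot schemes of curves and surfaces: virtual classes, integrals, Euler characteristics}, Geom. Topol. \textbf{25} (2021), 3425--3505.

\end{thebibliography}

\end{document}
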